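\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Quasi-analytic periodic approximation and a sharp criterion of absolute continuity for limit-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast a limit-periodic potential must be approximated by periodic ones for the spectrum to be purely absolutely continuous. Let $q_n$ be the periods and $\eps_n$ the errors. Under a polynomial side condition, absolute continuity is forced if and only if $\sum q_n^{-1}\log(1/\eps_n)=\infty$; otherwise the same rate allows Anderson localization. This replaces the Pastur--Tkachenko condition, which is superexponential in $q_{n+1}$, by an optimal one. We also obtain a subexponential Gordon lemma, the optimality of the exponent in the side condition, and a continuum version of the sufficient condition.
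\end{abstract}

\tableofcontents

\section{Introduction}

A periodic Schr\"odinger operator has purely absolutely continuous spectrum. A uniform limit of such operators can have spectrum of any type, and it has been understood since the early 1980s that the speed of convergence matters. Very fast convergence preserves absolute continuity \cite{AS,Ch,PT}, while slow convergence allows pure point spectrum \cite{P1}. See \cite{D,DF} for surveys. To our knowledge, the rate that separates these two behaviors has not been found.

Here we find it. Consider the operator on $\ell^2(\Z)$
\begin{equation}
(H_Vu)(x)=u(x+1)+u(x-1)+V(x)u(x).
\end{equation}
Fix integers $1=q_0<q_1<\cdots$ with $q_n\mid q_{n+1}$, and a nonincreasing sequence $\eps_n\in(0,1]$ tending to zero. Let $\cL=\cL(q,\eps)$ be the space of real $V$ for which there are $q_n$-periodic $V_n$ with
\[
\|V-V_n\|_\infty=O(\eps_n).
\]
We call the rate \emph{quasi-analytic} if
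\begin{equation}\label{QA}
\sum_n\frac1{q_n}\log\frac1{\eps_n}=\infty .
\end{equation}
For $q_n=2^n$ and $\eps_n=e^{-\omega(2^n)}$ with $\omega$ nondecreasing, this is the Denjoy--Carleman condition $\int^\infty\omega(t)t^{-2}dt=\infty$. We also use the side condition
\begin{equation}\label{S}
\eps_n\le (q_nq_{n+1})^{-\frac12-\delta}\qquad\text{for some $\delta>0$ and all large $n$.}
\end{equation}

\begin{thm}\label{thm:ac}
If \eqref{QA} and \eqref{S} hold, then $H_V$ has purely absolutely continuous spectrum for every $V\in\cL$.
\end{thm}

There is no smallness assumption, so the conclusion holds at every coupling. It also holds for every element of the hull. The theorem should be compared with two classical results.
\begin{itemize}
\item \emph{The Pastur--Tkachenko theorem} \cite{PT}, and its discrete version \cite{E}, give absolute continuity when
\begin{equation}\label{PT}
e^{bq_{n+1}}\eps_n\to0\qquad\text{for every }b>0 .
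\end{equation}
Later work on homogeneity of the spectrum \cite{FL} and on ballistic transport \cite{F,Y} assumes \eqref{PT}, or its variant with one large $b$. In Theorem \ref{thm:ac} the error may be subexponential in $q_n$, and only polynomial in $q_{n+1}$.
\item \emph{P\"oschel's examples} \cite{P1} are limit-periodic and localized. They rest on a summability condition of Brjuno--R\"ussmann type, which comes from a KAM scheme. We show that this condition marks the true threshold.
\end{itemize}

Our main application is the resulting criterion.

\begin{thm}\label{thm:crit}
Assume \eqref{S}. All $H_V$ with $V\in\cL$ have purely absolutely continuous spectrum if and only if \eqref{QA} holds. If \eqref{QA} fails, then for some $V\in\cL$ the operator $H_V$ has a complete set of exponentially decaying eigenfunctions.
\end{thm}

Our question is motivated in part by the work of Jitomirskaya and Zhang \cite{JZ}. Gordon's lemma \cite{G} uses a periodic approximation over two or three periods. They showed that an approximation which stays accurate over many periods does much more: it forces spectrally almost every energy well inside a band of the approximant. From this they obtained lower bounds on packing dimension. The accuracy they need is $e^{-C\Lambda q}$, where $\Lambda$ bounds the growth rate of the transfer matrices. In particular, any exponential accuracy suffices when the Lyapunov exponent vanishes. They do not study criteria for absolute continuity.

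Our proof also involves a comparison between the bands and the error, in two steps. First, $\Lambda$ is not an independent parameter when there are approximants at many scales. A band that is too short for the comparison concentrates the density of states, and this lowers the Lyapunov exponent by a definite amount. Under \eqref{QA} these amounts have infinite sum. So near every energy in the spectrum there are, infinitely often, bands far longer than the error (Theorem \ref{thm:bands}). Second, almost all of such a band survives every later approximation (Lemma \ref{lem:surv}). This is what yields absolute continuity in place of a bound on dimension.

\subsection{Main application}

In the dyadic case the threshold lies just below exponential decay.

\begin{cor}\label{cor:dyadic}
Let $q_n=2^n$, $c>0$, $a\ge0$, and $\eps_n=\exp(-c\,2^n/n^a)$ for large $n$. If $a\le1$, every $V\in\cL$ gives purely absolutely continuous spectrum. If $a>1$, some $V\in\cL$ gives Anderson localization.
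\end{cor}

This is a special case of Theorem \ref{thm:crit}. For example,
\[
V(x)=\lambda\sum_{n\ge1}e^{-2^n/n}\cos\big(2\pi x/2^n+\phi_n\big)
\]
has purely absolutely continuous spectrum for all real $\lambda$ and $\phi_n$. Theorem \ref{thm:ac} also allows the periods to grow arbitrarily fast: it applies to $\eps_n=e^{-cq_n}q_{n+1}^{-0.51}$ for any $c>0$ and any sequence $q_n$.

\subsection{Localization, absence of eigenvalues and proof of Theorem \ref{thm:crit}}

The negative half of the criterion is the following variant of P\"oschel's theorem. The method is his. We give a full proof because we need to track the rate of approximation.

\begin{thm}\label{thm:loc}
Suppose that
\begin{equation}\label{B}
\sum_n\frac1{q_n}\log\frac{q_{n+1}}{\eps_n}<\infty .
\end{equation}
Then there is $V\in\cL$ such that $H_V$ has a complete set of eigenfunctions $u_y$, $y\in\Z$, with $|u_y(x)|\le 2e^{-|x-y|}|u_y(y)|$.
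\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
If \eqref{QA} holds, apply Theorem \ref{thm:ac}. Suppose that it fails. By \eqref{S}, $\log q_{n+1}\le2\log(1/\eps_n)$ for large $n$. Hence \eqref{B} holds and Theorem \ref{thm:loc} applies.
\end{proof}

Without the side condition, \eqref{QA} still excludes localization.

\begin{thm}\label{thm:gordon}
If \eqref{QA} holds and $V\in\cL$, then $H_V$ has no eigenvalues, and the Lyapunov exponent vanishes at every point of the spectrum.
\end{thm}

For quasiperiodic operators, the sharp thresholds in Gordon's lemma are exponential \cite{AYZ,Liu}. For limit-periodic operators, Theorem \ref{thm:gordon} shows that subexponential accuracy can suffice. By Theorem \ref{thm:loc}, its hypothesis is optimal whenever $\sum q_n^{-1}\log q_{n+1}<\infty$.

\subsection{The side condition; corollaries for traces, small coupling and continuum operators}

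Some relation between $\eps_n$ and $q_{n+1}$ is needed in Theorem \ref{thm:ac}, since generic limit-periodic potentials have singular continuous spectrum \cite{Av,DG}. In fact the exponent $1/2$ in \eqref{S} cannot be lowered.

\begin{thm}\label{thm:half}
For every $0<\delta<1/2$ there are periods $q_n$, $q_n$-periodic $V_n$, and $V$ such that
\[
\|V-V_n\|_\infty\le e^{-nq_n}q_{n+1}^{-\frac12+\delta}\qquad\text{for all }n,
\]
and the spectrum of $H_V$ has Lebesgue measure zero.
\end{thm}

We do not know whether the power of $q_n$ in \eqref{S} is needed.

Let $D_n(E)$ be the trace of the transfer matrix of $V_n$ over the period $q_n$. The key estimate of \cite{JZ} keeps such traces away from $\pm2$ by an exponentially small margin. In our setting the margin is much larger.

\begin{cor}\label{cor:trace}
Under the assumptions of Theorem \ref{thm:ac}, spectrally almost every $E$ satisfies $|D_n(E)|\le2-n^{-3}$ for all large $n$.
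\end{cor}

At small coupling, the side condition alone produces absolutely continuous spectrum.

\begin{cor}\label{cor:small}
Assume \eqref{S} and let $V\in\cL$. For small $|\lambda|$, the essential support of the absolutely continuous spectrum of $H_{\lambda V}$ has measure at least $4-C|\lambda|^{2/3}$, where $C$ does not depend on $\lambda$.
\end{cor}

So, under \eqref{S}, the space $\cL$ contains a potential with a metal--insulator transition in the coupling exactly when \eqref{QA} fails.

Finally, the sufficient condition extends to the continuum, which is the setting of \cite{AS,Ch,PT}. Here the side condition is stronger, and we do not prove a converse.

\begin{thm}\label{thm:cont}
Let $V\in L^\infty(\R)$ be real, and let $V_n$ be real and $q_n$-periodic with $\|V-V_n\|_\infty=O(\eps_n)$. Assume \eqref{QA}, and that $\eps_n\le q_{n+1}^{-1-\delta}$ for some $\delta>0$ and all large $n$. Then $-d^2/dx^2+V$ has purely absolutely continuous spectrum on $L^2(\R)$.
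\end{thm}

After the preliminaries, Section \ref{sec:ac} reduces Theorem \ref{thm:ac} to Theorem \ref{thm:bands} and two lemmas, and proves them. It also contains the proofs of Theorems \ref{thm:gordon} and \ref{thm:cont} and of Corollaries \ref{cor:trace} and \ref{cor:small}. Theorem \ref{thm:loc} is proved in Section \ref{sec:loc}, and Theorem \ref{thm:half} in Section \ref{sec:half}.

\subsection{Preliminaries}

\subsubsection{Periodic operators}

We write $|\cdot|$ for Lebesgue measure, $\Sigma_U$ for the spectrum of $H_U$, and
\[
G_U(x;z)=\langle\delta_x,(H_U-z)^{-1}\delta_x\rangle .
\]
Let $U$ be $q$-periodic, where $q$ need not be the minimal period. We recall some standard Floquet theory \cite[Chapter 7]{T}.

The set $\Sigma_U$ is a union of $q$ closed intervals with disjoint interiors, the bands. They are swept out by the eigenvalues of the Hermitian $q\times q$ Floquet matrices $H_U(k)=H_0(k)+\mathrm{diag}(U)$. The density of states $N_U$ is given by
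\begin{equation}\label{dos}
\int f\,dN_U=\frac1{2\pi q}\int_0^{2\pi}\tr f(H_U(k))\,dk=\frac1q\sum_{x=1}^q\langle\delta_x,f(H_U)\delta_x\rangle ,
\end{equation}
and each band has mass $1/q$. The Lyapunov exponent satisfies the Thouless formula
\begin{equation}\label{thouless}
L_U(z)=\int\log|z-t|\,dN_U(t)\ge0 .
\end{equation}
It vanishes exactly on $\Sigma_U$.

For all but finitely many $E\in\Sigma_U$, the trace of the transfer matrix over a period equals $2\cos\theta$ with $\sin\theta\neq0$. There is then a Bloch solution $\psi$ with
\begin{equation}\label{bloch}
\psi(x+q)=e^{i\theta}\psi(x),\qquad 2\im\big(\overline{\psi(x)}\psi(x+1)\big)=1,
\end{equation}
and
\begin{equation}\label{green}
G_U(x;E+i0)=i|\psi(x)|^2,\qquad \frac{dN_U}{dE}=\frac1{\pi q}\sum_{x=1}^q|\psi(x)|^2 .
\end{equation}
Under $N_U$, the angle $\arccos(\cos\theta)$ is uniformly distributed on $[0,\pi]$.

\subsubsection{Density of states and reflectionless functions}

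Let $V\in\cL$. Multiplying $\eps_n$ by a constant affects neither \eqref{QA} nor \eqref{S}, after decreasing $\delta$. So here and in Section \ref{sec:ac} we assume that $\|V-V_n\|_\infty\le\eps_n$, and consider only $n$ with $\eps_n<1$. We abbreviate $H_V,\Sigma_V$ to $H,\Sigma$, and the objects attached to $V_n$ to $H_n,\Sigma_n,N_n,L_n$. The Hausdorff distance between $\Sigma$ and $\Sigma_n$ is at most $\eps_n$.

Apply the min-max principle to Floquet matrices of a common period. It shows that the quantile functions of $N_n$ and $N_m$ differ by at most $\|V_n-V_m\|_\infty$. Hence they converge uniformly to the quantile function of a measure $N$, the density of states of $H$, and
\begin{equation}\label{couple}
N_n([a,b])\le N([a-\eps_n,b+\eps_n]).
\end{equation}
The Lyapunov exponent of $H$ is $L(z)=\int\log|z-t|\,dN(t)$, see \cite{CS1}. The same comparison of quantile functions gives
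\begin{equation}\label{Lclose}
|L(z)-L_n(z)|\le\eps_n/\im z\qquad(\im z>0).
\end{equation}
So $L\ge0$ in the upper half-plane, and by monotone convergence also on $\R$. The function $\log|E-t|$ is therefore $N$-integrable, which means that
\begin{equation}\label{logint}
\int_0^1N([E-t,E+t])\,\frac{dt}t<\infty\qquad\text{for every }E\in\R .
\end{equation}
This observation is due to Craig and Simon \cite{CS1}.

A Herglotz function $F$ is \emph{reflectionless} on a Borel set $Z$ if $\arg F(t+i0)=\pi/2$ for almost every $t\in Z$. We use the following theorem of Poltoratski and Remling \cite{PR}. A short proof is included in the Appendix.

\begin{lemma}\label{lem:PR}
Let $F$ be a Herglotz function with measure $\mu=\mu_{ac}+\mu_s$, reflectionless on $Z$. Then for $\mu_s$-almost every $E$,
\[
\lim_{h\downarrow0}h^{-1}|Z\cap(E-h,E+h)|=0 .
\]
\end{lemma}

\section{Absolute continuity}\label{sec:ac}

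\subsection{Proof of Theorem \ref{thm:ac}}

The key statement compares the bands with the error of approximation.

\begin{thm}\label{thm:bands}
Assume \eqref{QA}, and let $0<\sigma\le1$. For every $E\in\R$,
\begin{equation}\label{small}
\liminf_{n\to\infty}\;q_nN_n\big([E-2\eps_n^\sigma,E+2\eps_n^\sigma]\big)=0 .
\end{equation}
If $E\in\Sigma$, then for infinitely many $n$ the operator $H_n$ has a band of length greater than $\eps_n^\sigma$ within distance $\eps_n$ of $E$.
\end{thm}

The next lemma bounds the amount of spectrum lost in one step. Its constant does not depend on the potentials, which lets us apply it at all scales.

\begin{lemma}\label{lem:surv}
Let $U$ be $p$-periodic and $U'$ be $q$-periodic, with $p\mid q$. If $\|U-U'\|_\infty\le\eps$ and $pq\eps^2\le1$, then
\[
|\Sigma_U\setminus\Sigma_{U'}|\le C_0(pq\eps^2)^{1/3},
\]
where $C_0$ is an absolute constant.
\end{lemma}

Let $Z$ be the set of energies that belong to $\Sigma_n$ for all large $n$.

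\begin{lemma}\label{lem:refl}
For every $x$, the function $G_V(x;\cdot)$ is reflectionless on $Z$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
Put $\sigma=\frac{4\delta}{9(1+2\delta)}$. By \eqref{S}, for large $m$ we have
\[
q_mq_{m+1}\eps_m^2\le\eps_m^{9\sigma},\qquad \eps_m\le 1/q_m\le2^{-m}.
\]
Also $\|V_{m+1}-V_m\|_\infty\le2\eps_m$. Lemma \ref{lem:surv} gives, for large $n$,
\begin{equation}\label{loss}
|\Sigma_n\setminus Z|\le\sum_{m\ge n}|\Sigma_m\setminus\Sigma_{m+1}|\le 2C_0\sum_{m\ge n}\eps_m^{3\sigma}\le 2C_0\eps_n^{2\sigma}\sum_{m\ge n}\eps_m^\sigma\le C\eps_n^{2\sigma}.
\end{equation}

Let $E\in\Sigma$ and $h_n=\eps_n^\sigma$. By Theorem \ref{thm:bands}, for infinitely many $n$ some band of $H_n$ is longer than $h_n$ and meets $[E-h_n,E+h_n]$. For these $n$,
\[
|Z\cap(E-2h_n,E+2h_n)|\ge h_n-Ch_n^2 .
\]
Thus
\begin{equation}\label{density}
\limsup_{h\downarrow0}h^{-1}|Z\cap(E-h,E+h)|\ge\tfrac12\qquad\text{for every }E\in\Sigma .
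\end{equation}
The spectral measure of $\delta_x$ is the measure of the Herglotz function $G_V(x;\cdot)$, and it is supported on $\Sigma$. By \eqref{density} and Lemmas \ref{lem:refl} and \ref{lem:PR}, its singular part vanishes. This holds for every $x$.
\end{proof}

\subsection{Long bands: proof of Theorem \ref{thm:bands}}

Suppose that \eqref{small} fails, and put $t_n=3\eps_n^\sigma$. By \eqref{couple} there are $c>0$ and $n_0$ such that
\[
t_n\le1,\qquad N([E-t_n,E+t_n])\ge c/q_n\qquad(n\ge n_0).
\]
Since $t_n$ decreases to zero, a telescoping sum gives, for $0<t\le1$,
\[
N([E-t,E+t])\ge c\sum_{n\ge n_0,\ t_n\le t}\Big(\frac1{q_n}-\frac1{q_{n+1}}\Big).
\]
Integrate against $dt/t$ and use $q_{n+1}\ge2q_n$:
\[
\int_0^1N([E-t,E+t])\,\frac{dt}t\ge\frac c2\sum_{n\ge n_0}\frac1{q_n}\log\frac1{t_n}=\infty .
\]
This contradicts \eqref{logint}, so \eqref{small} holds.

If $E\in\Sigma$, some band of $H_n$ lies within distance $\eps_n\le\eps_n^\sigma$ of $E$. If its length is at most $\eps_n^\sigma$, it is contained in the interval in \eqref{small}, and the expression there is at least $1$. This cannot happen for all large $n$. \qed

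\subsection{Survival of the bands: proof of Lemmas \ref{lem:surv} and \ref{lem:refl}}

We first show that the Lyapunov exponent created by a perturbation is, on average, quadratic in its size. The estimate is in the spirit of Koplienko's trace formula \cite{K} and of the Deift--Killip theorem \cite{DK}. The linear term is removed by positivity.

\begin{lemma}\label{lem:quad}
In the setting of Lemma \ref{lem:surv}, let $r>0$ and $K=\{E:[E-2r,E+2r]\subset\Sigma_U\}$. Then
\[
\int_KL_{U'}(E)\,dE\le C_1\eps^2/r
\]
with an absolute constant $C_1$.
\end{lemma}

\begin{proof}
Convolve the indicator of the $r$-neighborhood of $K$ with a smooth probability density supported in $[-r,r]$. We get a smooth $h$, supported in $\Sigma_U$, with $0\le h\le1$, $h=1$ on $K$, and $|h''|\le Cr^{-2}$. Let
\[
f(t)=\int\log|t-E|\,h(E)\,dE .
\]
Then $f'(t)=\int_0^\infty s^{-1}(h(t-s)-h(t+s))\,ds$. Differentiating and integrating by parts,
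\[
f''(t)=\int_0^\infty\frac{2h(t)-h(t-s)-h(t+s)}{s^2}\,ds\le\int_0^r\frac C{r^2}\,ds+\int_r^\infty\frac2{s^2}\,ds=:\frac{C_1}r .
\]
So $g(t)=C_1t^2/(2r)-f(t)$ is convex, and hence $A\mapsto\tr g(A)$ is convex on Hermitian matrices. Regard $U$ as $q$-periodic, and put $A=H_U(k)$ and $W=U'-U$. Midpoint convexity gives
\[
\tr f(A+W)+\tr f(A-W)-2\tr f(A)\le\frac{C_1}r\tr W^2\le\frac{C_1}r\,q\eps^2 .
\]
Divide by $q$ and average over $k$. By \eqref{dos} and \eqref{thouless},
\[
\int\big(L_{U+W}+L_{U-W}-2L_U\big)h\,dE\le C_1\eps^2/r .
\]
Now $L_{U-W}\ge0$ everywhere, and $L_U=0$ on the support of $h$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:surv}]
We need a Combes--Thomas type bound:
\begin{equation}\label{CT}
\dist(E,\Sigma_{U'})\le2\sinh L_{U'}(E)\qquad(E\in\R).
\end{equation}
Let $E\notin\Sigma_{U'}$ and $\ell=L_{U'}(E)$. There is a nonzero solution of the form $e^{\ell x}v(x)$ with $v(x+q)=\pm v(x)$. It satisfies
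\[
(H_{U'}-E)v=(1-e^{\ell})\,v(\cdot+1)+(1-e^{-\ell})\,v(\cdot-1).
\]
In $\ell^2$ of one period, the right side has norm at most $2\sinh\ell\cdot\|v\|$. So $H_{U'}(0)$ or $H_{U'}(\pi)$ has an eigenvalue within $2\sinh\ell$ of $E$. This proves \eqref{CT}.

Let $0<s\le1$. By \eqref{CT}, the set $\{0<L_{U'}<s\}$ lies outside $\Sigma_{U'}$ and within distance $3s$ of it. There are $q$ bands, so this set has measure at most $6qs$. Also $|\Sigma_U\setminus K|\le4pr$. By Lemma \ref{lem:quad} and Chebyshev's inequality,
\[
|\Sigma_U\setminus\Sigma_{U'}|\le4pr+6qs+\frac{C_1\eps^2}{rs}.
\]
Choose $r$ and $s$ so that $pr=qs=(pq\eps^2)^{1/3}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:refl}]
The functions $\arg G_{V_n}(x;z)$ are harmonic in the upper half-plane, take values in $(0,\pi)$, and converge pointwise to $\arg G_V(x;z)$. Each is the Poisson integral of its boundary values. Poisson kernels span a dense subspace of $L^1(\R)$, so the boundary values converge weak-$*$ in $L^\infty(\R)$. By \eqref{green}, for $m\ge n$ the $m$-th boundary function equals $\pi/2$ almost everywhere on $\bigcap_{j\ge n}\Sigma_j$. Hence so does the limit. The union of these sets is $Z$.
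\end{proof}

\subsection{Proof of Theorem \ref{thm:gordon} and of Corollaries \ref{cor:trace} and \ref{cor:small}}

\begin{proof}[Proof of Theorem \ref{thm:gordon}]
Suppose that $Hu=Eu$ with $\|u\|=1$. Let $P_n$ be the spectral projection of $H_n$ for $I_n=[E-2\eps_n,E+2\eps_n]$. Since $\|(H_n-E)u\|\le\eps_n$, we have $\|P_nu\|^2\ge3/4$. On the other hand, \eqref{dos} gives $\|P_n\delta_x\|^2\le q_nN_n(I_n)$ for every $x$. By \eqref{small} with $\sigma=1$, a subsequence of $P_n$ tends to zero strongly. This is a contradiction.

Now let $E\in\Sigma$. For infinitely many $n$, Theorem \ref{thm:bands} gives a band $B$ of $H_n$ with $|B|>\eps_n^{1/4}$ and $\dist(E,B)\le\eps_n$. By the maximum principle, $L_n$ is bounded by the Green function of $\mathbb C\setminus B$ with pole at infinity. Hence $L_n(z)\le C(\dist(z,B)/|B|)^{1/2}$. Using \eqref{Lclose},
\[
L(E)\le L(E+i\eps_n^{1/2})\le\eps_n^{1/2}+C\eps_n^{1/8}\to0 .\qedhere
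\]
\end{proof}

\begin{rmk}
The proof that there are no eigenvalues uses only \eqref{dos}, \eqref{couple} and \eqref{logint}. These hold on $\Z^d$, the last by \cite{CS2}. So this part of Theorem \ref{thm:gordon} holds in every dimension, for nested period lattices of index $q_n$. Compare \cite{GN}, where only local approximation is assumed but the accuracy is exponential in the index.
\end{rmk}

\begin{proof}[Proof of Corollary \ref{cor:trace}]
By \eqref{density} and the Lebesgue density theorem, $|\Sigma\setminus Z|=0$. The normalization \eqref{bloch} implies $|\psi(x)|^2+|\psi(x+1)|^2\ge1$. So $dN_n/dE\ge1/(2\pi)$ on $\Sigma_n$, by \eqref{green}. The set $\{E\in\Sigma_n:|D_n(E)|>2-n^{-3}\}$ has $N_n$-measure $O(n^{-3/2})$, and therefore Lebesgue measure $O(n^{-3/2})$. By the Borel--Cantelli lemma, the claim holds for Lebesgue almost every $E\in\Sigma$. Theorem \ref{thm:ac} finishes the proof.
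\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:small}]
Take $V_0=0$, and apply Lemma \ref{lem:surv} to $\lambda V_m$ and $\lambda V_{m+1}$ for all $m\ge0$. By \eqref{S}, the series $\sum(q_mq_{m+1}\eps_m^2)^{1/3}$ converges. So for small $|\lambda|$ the set $Z$ attached to $\lambda V$ satisfies $|[-2,2]\setminus Z|\le C|\lambda|^{2/3}$. By Lemma \ref{lem:refl}, $\im G_{\lambda V}(0;E+i0)=|G_{\lambda V}(0;E+i0)|>0$ almost everywhere on $Z$.
\end{proof}

\subsection{The continuum case: proof of Theorem \ref{thm:cont}}

We keep the same notation and check each ingredient of the proof of Theorem \ref{thm:ac}.

By Floquet theory and the min-max principle, each band of $H_n$ has $N_n$-measure $1/q_n$, and \eqref{couple} holds. By \cite{JM},
\[
\partial_yL_n(E+iy)=\int\frac{y\,dN_n(t)}{(t-E)^2+y^2}\ge\frac{N_n([E-y,E+y])}{2y}.
\]
Here $L_n\ge0$, and $L_n(E+i)$ is bounded in $n$. Integrating over $0<y<1$ and using Fatou's lemma gives \eqref{logint}. So Theorem \ref{thm:bands} holds with the same proof.

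The diagonal Green functions $G_{V_n}(x,x;z)$ are Herglotz, are purely imaginary inside the bands, and converge to $G_V(x,x;z)$. So Lemma \ref{lem:refl} also holds with the same proof.

In place of Lemma \ref{lem:surv} we count bands. Fix $E$. At most $C(E)q_{m+1}$ bands of $H_{m+1}$ meet $[E-3,E+3]$, and $\Sigma_m$ lies within $2\eps_m$ of $\Sigma_{m+1}$. Hence
\[
|(\Sigma_m\setminus\Sigma_{m+1})\cap[E-1,E+1]|\le Cq_{m+1}\eps_m\le C\eps_m^{3\sigma},\qquad\sigma=\frac{\delta}{3(1+\delta)} .
\]
This gives \eqref{loss} within $[E-1,E+1]$, and then \eqref{density}.

By Lemma \ref{lem:PR}, the measure $\mu_x$ of $G_V(x,x;\cdot)$ is absolutely continuous for every $x$. For a bounded Borel set $S$ and a bounded interval $J$,
\[
\tr\big(\chi_J\,\chi_S(H)\,\chi_J\big)=\int_J\mu_x(S)\,dx .
\]
So $\chi_S(H)=0$ whenever $|S|=0$. \qed

\section{Localization}\label{sec:loc}

\subsection{Distal sequences and proof of Theorem \ref{thm:loc}}

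Following \cite{Cr,P1}, we prescribe the eigenvalues and solve for the potential. Let $\cA$ be the space of real sequences with finite norm
\[
\|f\|=\|f\|_\infty+[f],\qquad [f]=\sup\big\{|f(x)-f(y)|/\eps_n:\ n\ge0,\ x\equiv y\ (\mathrm{mod}\ q_n)\big\}.
\]
It is a Banach algebra with a shift-invariant norm, and $\cA\subset\cL$. For a matrix $X$ indexed by $\Z$, let $X_k(x)=X(x+k,x)$ and
\[
\|X\|_s=\sum_k e^{s|k|}\|X_k\|\qquad(s\ge0).
\]
These norms are submultiplicative and dominate the operator norm. We identify elements of $\cA$ with diagonal matrices.

\begin{lemma}\label{lem:distal}
There is $d\in\cA$ such that, for $n\ge1$ and $0<|k|<q_n$,
\[
\Big\|\frac1{d(\cdot+k)-d}\Big\|\le\Omega_n:=10\,q_n^4\,\eps_{n-1}^{-2}.
\]
\end{lemma}

\begin{lemma}\label{lem:kam}
Assume \eqref{B}. There are $\kappa>0$, $b\in\cA$ and an invertible matrix $Q$ with $\|Q^{\pm1}-I\|_1\le1/10$ such that
\[
(\kappa H_0+d+b)\,Q=Q\,d ,
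\]
where $H_0$ is the operator with zero potential.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Take $V=(d+b)/\kappa\in\cL$ and $u_y=Q\delta_y$. Then $H_Vu_y=\kappa^{-1}d(y)u_y$. The vectors $u_y$ are complete because $Q$ is invertible on $\ell^2(\Z)$. Finally, $|u_y(x)|\le1.1\,e^{-|x-y|}$ and $|u_y(y)|\ge0.9$.
\end{proof}

\subsection{Proof of Lemmas \ref{lem:distal} and \ref{lem:kam}}

\begin{proof}[Proof of Lemma \ref{lem:distal}]
Define the digits $a_n(x)=\lfloor (x\bmod q_{n+1})/q_n\rfloor$, and put
\[
\tau_n=\eps_nq_{n+1}^{-2},\qquad d(x)=\sum_{n\ge0}\tau_na_n(x).
\]
The total contribution of the digits with index at least $n$ lies between $0$ and
\begin{equation}\label{tail}
\sum_{m\ge n}\tau_m\Big(\frac{q_{m+1}}{q_m}-1\Big)=\sum_{m\ge n}\frac{\eps_m}{q_{m+1}}\Big(\frac1{q_m}-\frac1{q_{m+1}}\Big)\le\frac{\eps_n}{q_nq_{n+1}} .
\end{equation}
In particular, $d\in\cA$ and $[d]\le1$.

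Let $0<|k|<q_n$, and let $j<n$ be the largest index with $q_j\mid k$. The digits of $x$ and $x+k$ agree below $j$ and differ at $j$. By \eqref{tail}, the later digits contribute at most $\tau_j/2$. So
\[
|d(x+k)-d(x)|\ge\tau_j/2\ge\tau_{n-1}/2 .
\]
If $|f|\ge\tau$ pointwise, then $\|1/f\|\le\tau^{-1}+[f]\tau^{-2}$. The required norm is therefore at most $2\tau_{n-1}^{-1}+8\tau_{n-1}^{-2}\le\Omega_n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:kam}]
We use a linearly convergent scheme of R\"ussmann's type, see \cite{P2}. For $\nu\ge0$, let $K_\nu=q_n$, where $n\ge1$ is the largest index with $\Omega_n\le2^\nu\Omega_1$. A given $n$ occurs for at most $1+\log_2\Omega_{n+1}$ values of $\nu$. So \eqref{B} implies $\sum1/K_\nu<\infty$. Put
\[
s_\nu=1+\sum_{j\ge\nu}\frac4{K_j},\qquad\eta=\frac1{300\,\Omega_1},\qquad\kappa=\tfrac12\eta e^{-s_0}.
\]
We construct $b_\nu\in\cA$ and matrices $Q_\nu,R_\nu$ such that
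\begin{equation}\label{ind}
Q_\nu^{-1}(\kappa H_0+d+b_\nu)Q_\nu=d+R_\nu,\qquad\|R_\nu\|_{s_\nu}\le\eta4^{-\nu},\qquad\|Q_\nu^{\pm1}-I\|_{s_\nu}\le\tfrac1{10}.
\end{equation}
Start with $b_0=0$, $Q_0=I$ and $R_0=\kappa H_0$.

Suppose that \eqref{ind} holds. The map sending $c\in\cA$ to the main diagonal of $Q_\nu^{-1}cQ_\nu$ differs from the identity by at most $0.21$ in norm. So there is $c_\nu\in\cA$ with $\|c_\nu\|\le1.3\,\eta4^{-\nu}$ for which
\[
R'=R_\nu+Q_\nu^{-1}c_\nu Q_\nu
\]
has zero main diagonal. We have $\|R'\|_{s_\nu}\le3\eta4^{-\nu}$. Define $X=X^{(\nu)}$ by
\[
X_k=-\frac{R'_k}{d(\cdot+k)-d}\quad(0<|k|<K_\nu),\qquad X_k=0\quad\text{otherwise}.
\]
By Lemma \ref{lem:distal},
\[
\|X\|_{s_\nu}\le2^\nu\Omega_1\cdot3\eta4^{-\nu}=2^{-\nu}/100 .
\]
Let $R''$ be the part of $R'$ with $|k|\ge K_\nu$. Then $dX-Xd+R'=R''$, and $\|R''\|_{s_{\nu+1}}\le e^{-4}\|R'\|_{s_\nu}$.

Set $b_{\nu+1}=b_\nu+c_\nu$ and $Q_{\nu+1}=Q_\nu(I+X)$. The identity in \eqref{ind} then holds with
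\[
R_{\nu+1}=(I+X)^{-1}(R''+R'X),
\]
and
\[
\|R_{\nu+1}\|_{s_{\nu+1}}\le\tfrac{100}{99}\big(e^{-4}+\tfrac1{100}\big)\,3\eta4^{-\nu}\le\eta4^{-\nu-1}.
\]
Moreover,
\[
\|Q_{\nu+1}^{\pm1}-I\|_{s_{\nu+1}}\le\prod_{j\le\nu}\big(1-2^{-j}/100\big)^{-1}-1\le\tfrac1{10}.
\]
This closes the induction. The bounds on $c_\nu$ and $X^{(\nu)}$ are summable, so $b_\nu$ converges in $\cA$ and $Q_\nu^{\pm1}$ converge in $\|\cdot\|_1$. Let $\nu\to\infty$ in \eqref{ind}.
\end{proof}

\section{Optimality of the exponent $1/2$}\label{sec:half}

As in Avila's construction \cite{Av}, we concatenate stretches of potential, each of which is hyperbolic on a short interval of energies. What we add is a count of the length needed.

\begin{lemma}\label{lem:thin}
Let $U$ be $p$-periodic and let $\gamma,\rho\in(0,1)$. For every sufficiently small $\eta>0$ there are a multiple $q$ of $p$, with $p<q\le\eta^{-2-4\gamma}$, and a $q$-periodic $W$ such that
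\[
\|W\|_\infty\le\eta,\qquad|\Sigma_{U+W}|\le\rho .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:half}]
Choose $\gamma\in(0,1)$ with $a:=(2+4\gamma)(\frac12-\delta)<1$. Start with $V_0=0$. Given $V_n$, apply Lemma \ref{lem:thin} with $\rho=2^{-n-1}$ and $\eta=\eta_n$, and call the resulting potential $V_{n+1}$. Take $\eta_n$ so small that
\[
q_n\eta_n\le2^{-n},\qquad2\eta_n\le e^{-nq_n}\eta_n^{a},
\]
and $\eta_n\le\eta_{n-1}/2$ if $n\ge1$. The limit $V$ satisfies
\[
\|V-V_n\|_\infty\le2\eta_n\le e^{-nq_n}\eta_n^a\le e^{-nq_n}q_{n+1}^{-\frac12+\delta}.
\]
Also $|\Sigma_V|\le|\Sigma_{V_n}|+4q_n\eta_n\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:thin}]
Choose a finite union $K\subset\Sigma_U$ of closed intervals, with $|\Sigma_U\setminus K|<\rho/2$, that avoids the finitely many energies where the trace over a period is $0$ or $\pm2$. On $K$, choose the Bloch data \eqref{bloch} for $U$ smoothly in $E$, with $\psi(0)>0$. Then $c=\psi(0)^2$ and $|e^{4i\theta}-1|$ are bounded below on $K$. All estimates below are uniform on $K$ as $\eta\to0$.

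\emph{One stretch.} Fix $E_0\in K$ and let $\theta_0=\theta(E_0)$. Let $m=\lfloor\eta^{-1/2}\rfloor$, and let $\ell$ be the least multiple of $m$ above $\eta^{-1-\gamma}$. On $[0,\ell p)$, set
\[
W(jp)=\eta\cos2j\theta_0\quad(0\le j<\ell),\qquad W=0\ \text{ at the other sites}.
\]
Let $E\in K$ with $|E-E_0|\le\eta^{1+2\gamma}$, and let $u$ be a real solution for $U+W$ at energy $E$. Define $\zeta_j\in\mathbb C$ by requiring $u=2\re(\zeta_j\psi)$ at the sites $jp-1$ and $jp$. The perturbation at $jp$ changes $u(jp+1)$ by $-W(jp)u(jp)$. By \eqref{bloch},
\[
\zeta_{j+1}=\zeta_j+iW(jp)\,u(jp)\,\overline{\psi(jp)}=\zeta_j+icW(jp)\big(\zeta_j+e^{-2ij\theta}\,\overline{\zeta_j}\big).
\]
We have $\ell|\theta-\theta_0|=O(\eta^\gamma)$. Summing geometric series over any $m$ consecutive indices in $[0,\ell)$ gives
\[
\sum W(jp)=O(\eta),\qquad\sum W(jp)e^{-2ij\theta}=\tfrac12\eta m\,(1+o(1)).
\]
The terms of higher order over these $m$ steps are $O(\eta^2m^2)$. Hence
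\[
\zeta_{j+m}=\zeta_j+\tfrac12c\eta m\big(i\overline{\zeta_j}+o(1)|\zeta_j|\big),
\]
and so
\[
\im\zeta_{j+m}^2=\im\zeta_j^2+c\eta m(1+o(1))|\zeta_j|^2\ge\big(1+\tfrac12c\eta m\big)\im\zeta_j^2 .
\]
Starting from $\zeta_0^2=i$ and iterating $\ell/m$ times, we get $|\zeta_\ell|^2\ge\exp(c\eta^{-\gamma}/4)$. Thus the transfer matrix across the stretch has norm at least $M=\exp(c'\eta^{-\gamma})$, with $c'>0$ independent of $\eta$.

\emph{Concatenation.} Choose an $\eta^{1+2\gamma}$-dense subset of $K$ with $O(\eta^{-1-2\gamma})$ points. Place the corresponding stretches one after another, and extend $W$ periodically. The period $q$ is a multiple of $p$ and is $O(\eta^{-2-3\gamma})$. For every $E\in K$, some transfer matrix of $U+W$ has norm at least $M$.

\emph{Measure of the spectrum.} We argue as in \cite{L,Av}. Let $\tilde\psi$ be the Bloch solution \eqref{bloch} for $U+W$. Every entry of every transfer matrix has the form $\pm2\im(\overline{\tilde\psi(y)}\tilde\psi(x))$. By \eqref{green}, all these matrices have norm at most $4\pi q\,dN_{U+W}/dE$. Since $N_{U+W}$ is a probability measure,
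\[
|K\cap\Sigma_{U+W}|\le4\pi q/M\to0 .
\]
Finally, $\Sigma_{U+W}$ lies within $\eta$ of $\Sigma_U$. So
\[
|\Sigma_{U+W}|\le2p\eta+\rho/2+4\pi q/M\le\rho
\]
for small $\eta$.
\end{proof}

\appendix
\section{Appendix: proof of Lemma \ref{lem:PR}}

Let $I=(E-h,E+h)$, $S=Z\cap I$ and $z=E+ih$. The function $\sqrt{i/F}$ has argument in $(-\pi/4,\pi/4)$. So its real part is a positive harmonic function, lying between $|F|^{-1/2}/\sqrt2$ and $|F|^{-1/2}$. It dominates the Poisson integral of its boundary values, and the Poisson kernel at $z$ is at least $1/(2\pi h)$ on $I$. Hence
\[
\int_I|F(t+i0)|^{-1/2}dt\le9h\,|F(z)|^{-1/2}.
\]
Almost everywhere on $S$ we have $|F(t+i0)|=\im F(t+i0)=\pi\,d\mu_{ac}/dt$. Also $|F(z)|\ge\im F(z)\ge\mu(I)/(2h)$. By H\"older's inequality,
\[
|S|^3\le\int_S|F|\,dt\,\Big(\int_S|F|^{-1/2}dt\Big)^2\le162\pi\,h^3\,\frac{\mu_{ac}(I)}{\mu(I)} .
\]
By the differentiation theorem for measures, $\mu_{ac}(I)/\mu(I)\to0$ as $h\downarrow0$ for $\mu_s$-almost every $E$. \qed

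\begin{thebibliography}{99}
\small
\bibitem{Av} A. Avila, On the spectrum and Lyapunov exponent of limit periodic Schr\"odinger operators, Comm. Math. Phys. 288 (2009).
\bibitem{AYZ} A. Avila, J. You, Q. Zhou, Sharp phase transitions for the almost Mathieu operator, Duke Math. J. 166 (2017).
\bibitem{AS} J. Avron, B. Simon, Almost periodic Schr\"odinger operators I. Limit periodic potentials, Comm. Math. Phys. 82 (1981).
\bibitem{Ch} V. Chulaevskii, On perturbations of a Schr\"odinger operator with periodic potential, Russian Math. Surveys 36 (1981).
\bibitem{Cr} W. Craig, Pure point spectrum for discrete almost periodic Schr\"odinger operators, Comm. Math. Phys. 88 (1983).
\bibitem{CS1} W. Craig, B. Simon, Subharmonicity of the Lyaponov index, Duke Math. J. 50 (1983).
\bibitem{CS2} W. Craig, B. Simon, Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices, Comm. Math. Phys. 90 (1983).
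\bibitem{D} D. Damanik, Schr\"odinger operators with dynamically defined potentials, Ergodic Theory Dynam. Systems 37 (2017).
\bibitem{DF} D. Damanik, J. Fillman, Spectral properties of limit-periodic operators, in: Analysis and Geometry on Graphs and Manifolds, London Math. Soc. Lecture Note Ser. 461 (2020).
\bibitem{DG} D. Damanik, Z. Gan, Spectral properties of limit-periodic Schr\"odinger operators, Commun. Pure Appl. Anal. 10 (2011).
\bibitem{DK} P. Deift, R. Killip, On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials, Comm. Math. Phys. 203 (1999).
\bibitem{E} I. Egorova, Spectral analysis of Jacobi limit-periodic matrices, Dokl. Akad. Nauk Ukrain. SSR Ser. A (1987), no. 3.
\bibitem{F} J. Fillman, Ballistic transport for limit-periodic Jacobi matrices with applications to quantum many-body problems, Comm. Math. Phys. 350 (2017).
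\bibitem{FL} J. Fillman, M. Luki\'c, Spectral homogeneity of limit-periodic Schr\"odinger operators, J. Spectr. Theory 7 (2017).
\bibitem{G} A. Gordon, The point spectrum of the one-dimensional Schr\"odinger operator, Uspekhi Mat. Nauk 31 (1976).
\bibitem{GN} A. Gordon, A. Nemirovski, Absence of eigenvalues for quasi-periodic lattice operators with Liouville frequencies, Int. Math. Res. Not. (2017).
\bibitem{JZ} S. Jitomirskaya, S. Zhang, Quantitative continuity of singular continuous spectral measures and arithmetic criteria for quasiperiodic Schr\"odinger operators, J. Eur. Math. Soc. 24 (2022).
\bibitem{JM} R. Johnson, J. Moser, The rotation number for almost periodic potentials, Comm. Math. Phys. 84 (1982).
\bibitem{K} L. Koplienko, The trace formula for perturbations of nonnuclear type, Sibirsk. Mat. Zh. 25 (1984).
\bibitem{L} Y. Last, A relation between a.c. spectrum of ergodic Jacobi matrices and the spectra of periodic approximants, Comm. Math. Phys. 151 (1993).
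\bibitem{Liu} W. Liu, A doubled Gordon threshold for palindromic quasiperiodic Schr\"odinger operators, arXiv:2607.24188.
\bibitem{PT} L. Pastur, V. Tkachenko, Spectral theory of a class of one-dimensional Schr\"odinger operators with limit-periodic potentials, Trans. Moscow Math. Soc. 51 (1989).
\bibitem{PR} A. Poltoratski, C. Remling, Reflectionless Herglotz functions and Jacobi matrices, Comm. Math. Phys. 288 (2009).
\bibitem{P1} J. P\"oschel, Examples of discrete Schr\"odinger operators with pure point spectrum, Comm. Math. Phys. 88 (1983).
\bibitem{P2} J. P\"oschel, KAM \`a la R, Regul. Chaotic Dyn. 16 (2011).
\bibitem{T} G. Teschl, Jacobi Operators and Completely Integrable Nonlinear Lattices, Amer. Math. Soc., 2000.
\bibitem{Y} G. Young, Ballistic transport for limit-periodic Schr\"odinger operators in one dimension, J. Spectr. Theory 13 (2023).
\end{thebibliography}

\end{document}
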